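\documentclass[10pt,a4paper]{article}

\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\n}{\mathsf{n}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\dW}{\mathsf{d_W}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\BM}{\mathsf{BM}^*}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}_\infty}
\newcommand{\law}{\mathrm{law}}
\newcommand{\pk}{\vartriangleleft}

\begin{document}

\title{Equivalence and Tensorization of Curvature-Dimension Conditions for Branching Metric Measure Spaces}
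\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the curvature-dimension condition $\CD(K,N)$ of Lott, Sturm and Villani with no assumption on the branching of geodesics. We prove that, for all $K\in\R$ and $N\in(1,\infty)$, it is {\em equivalent} on every metric measure space to the reduced condition $\CD^*(K,N)$ and to the entropic condition $\CD^e(K,N)$. We also prove that it has the {\em tensorization property} on arbitrary spaces, including the case $N=\infty$.

In particular, every $\CD^*(K,N)$ space satisfies the Brunn-Minkowski, Bishop-Gromov and Bonnet-Myers estimates with their sharp constants.
\end{abstract}

\section{Introduction}

Sturm \cite{sa,sb} and Lott \& Villani \cite{lv} defined lower Ricci bounds for a metric measure space $(\M,\sd,\m)$ through the behavior of entropies along optimal transports. Several versions of their condition are in use. To state them, let $\cP(\M,\sd,\m)$ be the set of probability measures $\nu=\rho\m$ with bounded support, equipped with the $\mathsf{L}_2$-Wasserstein distance $\dW$, and put
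$$\mathsf{S}_N(\nu)=-\int\rho^{1-1/N}d\m,\qquad \sH(\nu)=-\mathsf{Ent}(\nu|\m)=-\int\rho\log\rho\,d\m .$$
For $t\in[0,1]$ and $\kappa<\pi^2$ let $\sigma^{(t)}[\kappa]=\sin(t\sqrt\kappa)/\sin\sqrt\kappa$. This means $t$ for $\kappa=0$ and a quotient of hyperbolic sines for $\kappa<0$. For $\kappa\ge\pi^2$ let $\sigma^{(t)}[\kappa]=\infty$. The distortion coefficients are
$$\sigma^{(t)}_{K,N}(\theta)=\sigma^{(t)}[K\theta^2/N],\qquad \tau^{(t)}_{K,N}(\theta)=t^{1/N}\sigma^{(t)}_{K,N-1}(\theta)^{1-1/N}.$$

\begin{itemize}
\item[$\rightarrow$] $\CD(K,N)$ asks that any $\nu_0=\rho_0\m$ and $\nu_1=\rho_1\m$ in $\cP(\M,\sd,\m)$ have an optimal coupling $\mathsf q$ and a connecting geodesic $(\nu_t)$ in $\cP(\M,\sd,\m)$ with
\begin{equation}\label{CD}
-\mathsf{S}_{N'}(\nu_t)\ge\int\Big[\tau^{(1-t)}_{K,N'}(\sd(x,y))\rho_0(x)^{-1/N'}+\tau^{(t)}_{K,N'}(\sd(x,y))\rho_1(y)^{-1/N'}\Big]d\mathsf q(x,y)
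\end{equation}
for all $t\in[0,1]$ and $N'\ge N$.
\item[$\rightarrow$] The {\em reduced} condition $\CD^*(K,N)$ of Bacher \& Sturm \cite{bs} asks for the same with $\sigma$ in place of $\tau$.
\item[$\rightarrow$] The {\em entropic} condition $\CD^e(K,N)$ of Erbar, Kuwada \& Sturm \cite{eks} asks that any $\nu_0,\nu_1\in\cP(\M,\sd,\m)$ of finite entropy be joined by a geodesic with
\begin{equation}\label{CDe}
e^{\sH(\nu_t)/N}\ge\sigma^{(1-t)}_{K,N}(W)\,e^{\sH(\nu_0)/N}+\sigma^{(t)}_{K,N}(W)\,e^{\sH(\nu_1)/N},\qquad W=\dW(\nu_0,\nu_1).
\end{equation}
\item[$\rightarrow$] $\CD(K,\infty)$ asks instead for $\sH(\nu_t)\ge(1-t)\sH(\nu_0)+t\sH(\nu_1)+\frac K2t(1-t)W^2$. We identify $\CD^*(K,\infty)$ with this condition.
\end{itemize}
As in \cite{bs}, all conditions are imposed on measures with bounded support.

\bigskip

The structure of these conditions is well understood when geodesics do not branch. For non-branching spaces, Sturm \cite{sa} proved that $\CD(K,\infty)$ tensorizes. Bacher \& Sturm \cite{bs} proved tensorization and the local-to-global property for $\CD^*(K,N)$, and Deng \& Sturm \cite{ds} treated the tensorization of $\CD(K,N)$. For {\em essentially} non-branching spaces, $\CD^*(K,N)$ is equivalent to $\CD^e(K,N)$ by \cite{eks}. It is equivalent to $\CD(K,N)$ by the globalization theorem of Cavalletti \& Milman \cite{cm}, which Li \cite{li} extended to infinite measures. Tensorization is also known for spaces with Riemannian curvature bounds \cite{agsb,eks}, which are essentially non-branching by \cite{rs}.

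However, non-branching is not stable under convergence, and it fails already for $(\R^n,\|\cdot\|_\infty)$; see \cite{mag} for a more singular example. Rajala constructed geodesics with bounded densities in branching spaces \cite{ra,rb}. He also showed that the local-to-global property is {\em false} for them \cite{rc}. To our knowledge, two questions have remained open for general spaces:
\begin{itemize}
\item[$\vartriangleright$] Does $\CD^*(K,N)$, or $\CD^e(K,N)$, imply $\CD(K,N)$?
\item[$\vartriangleright$] Does any of these conditions pass to products, even for $K=0$ or $N=\infty$?
\end{itemize}

\bigskip

We answer both in the affirmative. For every metric measure space, every $K\in\R$ and every $N\in(1,\infty)$,
$$\CD^e(K,N)\Leftrightarrow\CD^*(K,N)\Leftrightarrow\CD(K,N)$$
(Theorem \ref{equiv}). For arbitrary factors and $N_i\in[1,\infty]$,
$$\CD^*(K,N_i)\text{ for }\M_1,\dots,\M_k\quad\Rightarrow\quad\CD\Big(K,\sum_iN_i\Big)\text{ for }\bigotimes_i\M_i$$
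(Theorem \ref{tensor}). Thus non-branching can be removed from the tensorization theorem of \cite{bs}, and its conclusion improves from $\CD^*$ to $\CD$.

\medskip

In a non-branching space one cuts a transport into pieces and uses that their intermediate measures are mutually singular. We need substitutes for this. The first is a packing theorem, which turns a Brunn-Minkowski inequality into a pointwise volume estimate at the price of changing the coupling (Section \ref{secpack}). The second is a construction of geodesics backwards in time, in which these changes do no harm (Sections \ref{sectrans} and \ref{secfull}). The third is an entropy inequality for optimal couplings on products (Section \ref{sectensor}).

Several ideas come from earlier work. Conditioning on level sets of an intermediate Kantorovich potential, the associated change of variables, and Riccati-type bounds for time derivatives of the potential are due to Cavalletti \cite{cav} and Cavalletti \& Milman \cite{cm}. Monotone transports along the rays of a distance function are used as in \cite{cmo}. Maximizing over intermediate measures and building a geodesic step by step follow Rajala \cite{ra,rb}. Our auxiliary condition $\BM(K,N)$ is a variant of the strong Brunn-Minkowski inequality, which Magnabosco, Portinale \& Rossi \cite{mpr} showed to be equivalent to $\CD(K,N)$ on essentially non-branching spaces. The globalization theorem itself is used only for dimensions below $2$, where we show that branching is negligible.

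\section{A Brunn-Minkowski Condition}

A {\em metric measure space} is a complete separable metric space with a locally finite Borel measure. We may and do assume $\M=\mathsf{supp}(\m)$. Under each of the above conditions, bounded sets have finite measure, and for $N<\infty$ the space is proper and geodesic \cite{sa,sb,bs,eks}. On probability measures carried by a fixed bounded set, $\sH$ and $-\mathsf S_N$ (for $N>1$) are weakly upper semicontinuous \cite{sa,sb}. Here $\mathsf S_N$ is computed from the absolutely continuous part, and $\sH=-\infty$ if there is a singular part.

We use the language of random variables. In Sections \ref{secpack}--\ref{secfull} the underlying measure may have any finite mass; $\E$ denotes the integral and $\law$ the push-forward. Random vectors with a common marginal are glued by conditional independence. When an object is chosen for each value of a parameter, the requirements are Borel conditions, and we choose it measurably by the Jankov-von Neumann theorem.

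\begin{lemma}\label{coeff}
Let $t\in(0,1)$.
\begin{itemize}
\item[(i)] The function $\sigma^{(t)}[\cdot]:\R\to(0,\infty]$ is continuous, non-decreasing and log-convex.
\item[(ii)] $\log(\sigma^{(t)}[\kappa]/t)=(1-t^2)\big(\kappa/6+O(\kappa^2)\big)$ as $\kappa\to0$, uniformly in $t$.
\item[(iii)] For $0<N<N'$ we have $t^{N'-N}(\sigma^{(t)}_{K,N})^N\ge(\sigma^{(t)}_{K,N'})^{N'}$. For $N>1$ the same holds for $\tau$, and $\tau^{(t)}_{K,N}\ge\sigma^{(t)}_{K,N}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\kappa<\pi^2$, Euler's product gives $\sigma^{(t)}[\kappa]=t\prod_{j\ge1}\frac{j^2\pi^2-t^2\kappa}{j^2\pi^2-\kappa}$. Each factor is increasing and log-convex, and expanding the logarithms gives (ii). The first inequality in (iii) is log-convexity between $K\theta^2/N$ and $0$. The other two follow from it and the definition of $\tau$.
\end{proof}

\begin{definition}
Let $N\in(1,\infty)$. A proper geodesic metric measure space satisfies $\BM(K,N)$ if the following holds. Let $\nu_0,\nu_1$ be probability measures with compact support, let $v_0,v_1\ge0$ be numbers with $v_i\nu_i\le\m$, and let $t\in(0,1)$. Then $\nu_0,\nu_1$ have a $t$-midpoint $\nu$ such that every Borel set $E$ with $\nu(E)=1$ satisfies
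\begin{equation}\label{BM}
\m(E)^{1/N}\ge\sigma^{(1-t)}_{K,N}(W)\,v_0^{1/N}+\sigma^{(t)}_{K,N}(W)\,v_1^{1/N},\qquad W=\dW(\nu_0,\nu_1),
\end{equation}
where $\infty\cdot0=0$.
\end{definition}

\begin{lemma}\label{toBM}
Let $N\in(1,\infty)$.
\begin{itemize}
\item[(i)] Each of $\CD^*(K,N)$ and $\CD^e(K,N)$ implies $\BM(K,N)$. On a proper geodesic space it suffices that (\ref{CDe}) hold for each $t$ with some $t$-midpoint.
\item[(ii)] $\BM(K,N)$ implies $\BM(K,N')$ for $N'>N$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By Jensen's inequality, $\m(E)^{1/N}\ge-\mathsf S_N(\nu)\ge e^{\sH(\nu)/N}$. So it suffices to bound $-\mathsf S_N(\nu)$ below by the right side of (\ref{BM}). Let $v_0,v_1>0$. Under (\ref{CDe}) we use $\sH(\nu_i)\ge\log v_i$. Under $\CD^*(K,N)$ we use $\rho_i\le1/v_i$ and the convexity of $\sigma^{(t)}[\cdot]$. If $v_i=0$, we approximate $\nu_i$ by measures with bounded densities and uniformly bounded supports. The bound then passes to a limit of the midpoints by upper semicontinuity.

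(ii) This follows from Lemma \ref{coeff}(iii) and H\"older's inequality.
\end{proof}

\section{Packings}\label{secpack}

Let $X$ be a random point and $v\ge0$ a random number, which we call a {\em label}. We say that $(X,v)$ is a {\em packing} of a measure $\n$, and write $(X,v)\pk\n$, if
$$\E[v\,g(X)]\le\int g\,d\n\qquad\text{for all Borel }g\ge0 .$$
If $\law(X)=\rho\n$, this means $\E[v|X]\le1/\rho(X)$. Packings of a fixed finite measure are closed under convergence in law.

\subsection{The Packing Theorem}

Let $A_0,A,A_1$ be compact metric spaces with finite measures $\n_0,\n,\n_1$. Let $\Lambda\subseteq A_0\times A\times A_1$ be a compact set with the {\em splicing property}
$$(x,z,y),\ (x',z,y')\in\Lambda\quad\Rightarrow\quad(x,z,y')\in\Lambda .$$
For closed sets $B_i\subseteq A_i$, let $Z(B_0,B_1)$ be the compact set of all $z$ such that $(x,z,y)\in\Lambda$ for some $x\in B_0$, $y\in B_1$. A {\em plan} is a finite measure $P$ on $\Lambda\times[0,\infty)^2$, with coordinates $(x,z,y,v,w)$, under which $(x,v)\pk\n_0$ and $(y,w)\pk\n_1$. A {\em recoupling} of $P$ is a plan with the same law of $(x,v)$ and the same law of $(y,w)$. Fix $p>1$ and $c_0,c_1>0$, and put
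$$\Theta(v,w)=\big(c_0v^{1/p}+c_1w^{1/p}\big)^p .$$

\begin{theorem}[Packing]\label{packing}
Assume that
\begin{equation}\label{V}
\n(Z(B_0,B_1))\ge\int_{\{x\in B_0,\,y\in B_1\}}\Theta(v,w)\,dP\qquad\text{for all closed }B_0,B_1
\end{equation}
holds for all plans $P$ with constant labels. Then every plan has a recoupling under which $(z,\Theta(v,w))\pk\n$.
\end{theorem}

\begin{proof}
{\em Step 1: If all recouplings of a plan satisfy (\ref{V}), then the conclusion holds for this plan.}

The recouplings form a weakly compact convex set. For continuous $h>0$, the map $P\mapsto\int h(z)\Theta\,dP$ is finite, affine and lower semicontinuous on it. By the minimax theorem it suffices to find, for each such $h$, a recoupling with $\int h(z)\Theta\,dP\le\int h\,d\n$.

Let $P$ be a recoupling that minimizes $\int\log h(z)\,dP$. Apply Kantorovich duality \cite[Theorem 5.10]{vi} to the lower semicontinuous cost $\min\{\log h(z):(x,z,y)\in\Lambda\}$, with $\min\emptyset=\infty$. It gives continuous $f_k,g_k>0$ such that $f_k(x)g_k(y)\le h(z)$ on $\Lambda$ and $\log f_k(x)+\log g_k(y)\to\log h(z)$ in $\mathsf L_1(P)$.

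Let $f_k^*(z)$ and $g_k^*(z)$ be the maxima of $f_k(x)$ and of $g_k(y)$ over the triples in $\Lambda$ with middle point $z$, and zero if there is no such triple. Splicing gives $f_k^*g_k^*\le h$. Therefore, by (\ref{V}),
$$\int h\,d\n\ge\int_0^\infty\!\!\int_0^\infty\n\big(Z(\{f_k\ge a\},\{g_k\ge b\})\big)\,da\,db\ge\int f_k(x)g_k(y)\,\Theta\,dP .$$
Fatou's lemma completes this step. In particular, the theorem holds for constant labels.

\medskip

{\em Step 2: Every plan satisfies (\ref{V}).}

We may replace $\Lambda$ by $\Lambda\cap(B_0\times A\times B_1)$. Put $Z=Z(B_0,B_1)$. Given a plan, discard the set $\{\Theta=0\}$, multiply the measure by $\Theta$, and divide both labels by $\Theta$. The result is a plan of mass $\int\Theta\,dP$ whose labels have the form
$$v(\lambda)=\big((1-\lambda)/c_0\big)^p,\qquad w(\lambda)=(\lambda/c_1)^p,\qquad\lambda\in[0,1].$$
Plans of this form are a weakly compact set of measures on $\Lambda\times[0,1]$, because $v(\lambda)+w(\lambda)$ is bounded away from zero. Let $Q$ be one of maximal mass $|Q|$. Then $\int\Theta\,dP\le|Q|$ for every plan $P$, and it remains to prove $|Q|\le\n(Z)$.

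Divide $[0,1]$ into intervals $I$ of length $\delta<1$, and let $Q_I$ be the restriction of $Q$ to $\{\lambda\in I\}$. It admits the constant labels $v(\sup I)$ and $w(\inf I)$, for which $\Theta=(1-\delta)^p$. By Step 1 there is a measure $Q_I'$ on $\Lambda$ with the same laws of $x$ and of $y$, such that the law $\mu_I$ of $z$ satisfies
$$(1-\delta)^p\mu_I\le\n|_Z .$$
Attach $\lambda_0\in I$ to $x$ and $\lambda_1\in I$ to $y$, so that $(x,\lambda_0)$ and $(y,\lambda_1)$ have the laws of $(x,\lambda)$ and $(y,\lambda)$ under $Q_I$. Sum over $I$. Then make $(x,\lambda_0)$ and $(y,\lambda_1)$ conditionally independent given $z$, keeping the joint law of each with $z$.

By splicing, the resulting measure $Q''$ is a plan with labels $v(\lambda_0),w(\lambda_1)$. Its mass is $|Q|$, and $\int(\lambda_1-\lambda_0)\,dQ''=0$. Maximality gives
$$\int(1+\lambda_1-\lambda_0)^p\,dQ''\le|Q| .$$
Since $p>1$, strict convexity forces $\lambda_0=\lambda_1$ almost everywhere. By conditional independence, $\lambda_0$ is then a function of $z$. Hence the $\mu_I$ are mutually singular and $(1-\delta)^p|Q|\le\n(Z)$. Let $\delta\to0$.
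\end{proof}

Step 2 is modelled on the decomposition of a bipartite network into blocks with constant ratio of supply to demand, cf.\ \cite{fu}.

\subsection{Calibrated Geodesics}

Assume $\BM(K,N)$. Fix probability measures $\nu_0,\nu_1$ with compact supports $\mathcal S_0,\mathcal S_1$, and let $D$ be the diameter of $\mathcal S_0\cup\mathcal S_1$. For a continuous function $\varphi_0$ on $\mathcal S_0$ put
$$\varphi_t(y)=\min_{x\in\mathcal S_0}\Big[\varphi_0(x)+\frac{\sd^2(x,y)}{2t}\Big],\qquad y\in\M,\ t>0 .$$
The triangle inequality gives, for $0\le t<t'$ (and $x\in\mathcal S_0$ if $t=0$),
\begin{equation}\label{HL}
\varphi_{t'}(y)-\varphi_t(x)\le\frac{\sd^2(x,y)}{2(t'-t)} .
\end{equation}
By Kantorovich duality we can choose $\varphi_0$ so that, for $(t,t')=(0,1)$, equality holds almost everywhere for the optimal couplings of $\nu_0,\nu_1$.

Let $\cC$ be the compact set of geodesics $\gamma:[0,1]\to\M$ from $\mathcal S_0$ to $\mathcal S_1$ with $\varphi_1(\gamma_1)-\varphi_0(\gamma_0)=\ell^2/2$, where $\ell$ denotes the length of $\gamma$. Summing (\ref{HL}) over a partition of $[0,1]$ and using the Cauchy-Schwarz inequality gives the first of the following standard facts, and the others follow from it.
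\begin{itemize}
\item[(C1)] Consider a curve from $\mathcal S_0$ to $\mathcal S_1$ that is a constant speed geodesic on each interval of a partition. It belongs to $\cC$ if and only if equality holds in (\ref{HL}) for each of these intervals.
\item[(C2)] Two elements of $\cC$ that meet at a time $t\in(0,1)$ can be spliced there, and the result is in $\cC$. In particular they have the same length. Thus $\ell=\ell(t,\gamma_t)$ is a continuous function of $(t,\gamma_t)$ for $0<t<1$.
\item[(C3)] For a random $\gamma\in\cC$, the coupling $(\gamma_t,\gamma_{t'})$ is optimal. Every optimal coupling of the same marginals gives equality in (\ref{HL}) almost everywhere.
\end{itemize}

For a closed interval $I$, let $\cC_I$ consist of the elements of $\cC$ with length in $I$. For times $t_0<t<t_1$ we always write $t=(1-\alpha)t_0+\alpha t_1$. By (C2), the set
$$\Lambda=\{(\gamma_{t_0},\gamma_t,\gamma_{t_1}):\gamma\in\cC_I\}$$
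has the splicing property.

Suppose that the hypothesis of Theorem \ref{packing} holds for this $\Lambda$ and some $\n_0,\n,\n_1,\Theta$. Let $\gamma\in\cC_I$ be random, with labels $(\gamma_{t_i},v_i)\pk\n_i$. Recoupling and gluing produce a new random curve in $\cC_I$ and new labels with two properties:
\begin{itemize}
\item[$\ast$] The laws of $(\gamma|_{[0,t_0]},v_0)$ and of $(\gamma|_{[t_1,1]},v_1)$ are unchanged. This includes any further random variables that we attach to one of these two parts.
\item[$\ast$] $(\gamma_t,\Theta(v_0,v_1))\pk\n$.
\end{itemize}
We call this {\em resampling on $(t_0,t,t_1)$}. If $t_0>0$ or $t_1<1$, the new curve has the same speed as the nontrivial retained parts.

\begin{lemma}[Rough resampling]\label{rough}
Resampling in $\cC$ is possible on every $(t_0,t,t_1)$. All three measures are $\m$, restricted to a large ball, and
$$p=N,\qquad c_0=\sigma^{(1-\alpha)}_{-|K|,N}(D),\qquad c_1=\sigma^{(\alpha)}_{-|K|,N}(D).$$
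\end{lemma}

\begin{proof}
Consider a plan with constant labels, restricted to $\{x\in B_0,\ y\in B_1\}$ and normalized. By (C3) and (C1), every $\alpha$-midpoint of its end marginals is carried by $Z(B_0,B_1)$. Hence (\ref{BM}) implies (\ref{V}).
\end{proof}

The next lemma is a form of the metric Brenier theorem \cite{agsa}. The argument is of the type used in \cite{ch}.

\begin{lemma}[Lengths]\label{lengths}
If $\nu_0\ll\m$, there is a Borel function $\ell_0$ such that $\ell=\ell_0(\gamma_0)$ almost everywhere for every random $\gamma\in\cC$ with $\law(\gamma_0)\ll\nu_0$. If $\nu_1\ll\m$, the same holds at time $1$ with a function $\ell_1$.
\end{lemma}

\begin{proof}
It suffices to show that $\ell$ is a function of $\gamma_0$ whenever $\law(\gamma_0)\ll\m$. Indeed, we can then add the law of a given $\gamma$ to that of a fixed optimal transport from $\nu_0$ to $\nu_1$.

Suppose this fails. Then there are numbers $0\le a<b$, a compact set $B$ with $\m(B)>0$, and random $\gamma',\gamma''\in\cC$, both with initial law $\m|_B$, such that $\ell(\gamma')\le a$ and $\ell(\gamma'')\ge b$. Resample each of them on $(0,t,1)$ with the labels $1$ and $0$. By (C3), $\E\ell^2$ does not change.

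The laws of $\gamma'_t$ and $\gamma''_t$ now have mass $\m(B)$ and density at most $1+o(1)$ as $t\to0$. They are carried by the closed $tD$-neighborhood of $B$, whose measure tends to $\m(B)$. So their distance in total variation tends to zero. By (C2), $\E\ell(\gamma')^2-\E\ell(\gamma'')^2\to0$, a contradiction. The statement at time $1$ is symmetric.
\end{proof}

\section{Transversal Estimates}\label{sectrans}

In this section we assume $\BM(K,N)$ with $N>2$ and put $p=N-1>1$. We fix $I=[\theta,\theta']$ with $\theta>0$. Our aim is to divide $\m$ by the expansion in the direction of motion, and to show that the quotient satisfies a Brunn-Minkowski inequality of dimension $p$.

\subsection{Expansion along the Transport}

Let $C_t=\{\gamma_t:\gamma\in\cC_I\}$ and $C=\{(t,x):0<t<1,\ x\in C_t\}$. Let $(t,x)\in C$ and $t'\in(0,1)$. Comparing $\varphi_{t'}(x)$ with the endpoints of a curve through $(t,x)$ by means of (\ref{HL}), we get
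\begin{equation}\label{twosided}
-\frac{(t'-t)^2}{1-t'}\le\frac{2\big(\varphi_{t'}(x)-\varphi_t(x)\big)}{\ell(t,x)^2}+(t'-t)\le\frac{(t'-t)^2}{t'} .
\end{equation}
Thus $\partial_t\varphi_t(x)=-\ell(t,x)^2/2$ on $C$. Exchanging $t$ and $t'$ shows that $\ell(\cdot,x)^2$ is locally Lipschitz on $\{t:(t,x)\in C\}$.

The function $t\mapsto\varphi_t(x)$ is locally semiconcave, so its right derivative is differentiable for almost every $t$. At such points of $C$ we define
$$\zeta(t,x)=\partial_t^2\varphi_t(x)/\ell(t,x)^2 .$$
By (\ref{twosided}), $-1/(1-t)\le\zeta\le1/t$.

We call $t\in(0,1)$ {\em good} if $\zeta(t,\cdot)$ is defined $\m$-almost everywhere on $C_t$, and $t$ is a Lebesgue point of the two $\mathsf L_1(\m)$-valued maps $t\mapsto\ell^21_{C_t}$ and $t\mapsto\ell^2\zeta1_{C_t}$. Almost every time is good. Fix a good time $s$, and define for $t\ge s$
$$L(t,x)=\frac1{1-(t-s)\zeta(t,x)},\qquad\n_t=\frac{\ell(t,\cdot)^2}{L(t,\cdot)}\,\m|_{C_t},\qquad\Phi(t,x)=\varphi_t(x)-\frac{t-s}2\,\ell(t,x)^2 .$$
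We have $s/t\le1/L\le(1-s)/(1-t)$ and $L(s,\cdot)=1$. Along $\gamma\in\cC_I$ the value $\Phi(t,\gamma_t)=\varphi_s(\gamma_s)$ is constant. For a random point $X\in C_t$,
\begin{equation}\label{convert}
(X,v)\pk\n_t\quad\Leftrightarrow\quad\big(X,\ v\,L(t,X)/\ell(t,X)^2\big)\pk\m .
\end{equation}

\begin{lemma}\label{star}
Let $\gamma\in\cC_I$ and $s\le t<t'<1$, and suppose that $\zeta$ is defined at $(t,\gamma_t)$ and $(t',\gamma_{t'})$. Then
\begin{align}
L(t,\gamma_t)&\ge\frac{t'-t}{t'-s}+\frac{t-s}{t'-s}\,L(t',\gamma_{t'}),\label{star1}\\
L(t',\gamma_{t'})&\le\big(1+c\,(t'-t)\big)L(t,\gamma_t),\label{star2}
\end{align}
where $c$ depends only on $s$ and on an upper bound for $t$ that is smaller than $1$.
\end{lemma}

\begin{proof}
Write $\zeta,\zeta',L,L'$ for the values at the two points, and $\Delta=t'-t$. Apply (\ref{HL}) to the points $\gamma_t,\gamma_{t'}$ at the times $t+\delta a$ and $t'+\delta b$. The two sides agree to first order at $\delta=0$. The second order terms give
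$$\zeta'b^2-\zeta a^2\le(b-a)^2/\Delta\qquad\text{for all }a,b\in\R .$$
Taking the determinant, $(1+\Delta\zeta)(1-\Delta\zeta')\ge1$. Hence
$$\zeta L-\zeta'L'=LL'(\zeta-\zeta'-\Delta\zeta\zeta')\ge0 .$$
Both claims now follow from $L=1+(t-s)\zeta L$ and $L'=1+(t'-s)\zeta'L'$.
\end{proof}

\begin{lemma}[Level sets]\label{level}
For $a\in\R$ let $u_a$ be the distance from the set $\{\varphi_s\le a\}$. Let $(t,x)\in C$ with $t\ge s$ and $\Phi(t,x)=a$.
\begin{itemize}
\item[(i)] $u_a(x)=(t-s)\ell(t,x)$.
\item[(ii)] Let $\gamma\in\cC_I$ satisfy $\varphi_s(\gamma_s)=a$ and $\sd(\gamma_s,x)\le u_a(x)$. Then $\gamma|_{[0,s]}$, followed on $[s,t]$ by any geodesic from $\gamma_s$ to $x$, extends to an element of $\cC_I$.
\item[(iii)] The map $(t,x)\mapsto(\Phi(t,x),x)$ is injective on $C\cap\{t\ge s\}$. It sends $dt\,\n_t(dx)$ to the restriction of $da\,\m(dx)$ to its image.
\end{itemize}
\end{lemma}

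\begin{proof}
Parts (i) and (ii) are trivial for $t=s$, so let $t>s$ and $r=(t-s)\ell(t,x)$. Then $\varphi_t(x)=a+r^2/(2(t-s))$, and (\ref{HL}) gives $u_a(x)\ge r$. A curve through $(t,x)$ shows $u_a(x)\le r$. In (ii) we therefore have equality in (\ref{HL}) for $(s,\gamma_s)$ and $(t,x)$. We continue with any curve of $\cC_I$ through $(t,x)$ and apply (C1).

Suppose $\Phi(t',x)=\Phi(t,x)$. Applying (ii) to a curve through $(t',x)$ gives $\ell(t',x)=\ell(t,x)$, and then $t'=t$ by (i). Finally, $\Phi=\varphi_t+(t-s)\partial_t\varphi_t$ on $C$. For fixed $x$ this function is locally Lipschitz in $t$, with derivative $-\ell^2/L$ almost everywhere. The one-dimensional area formula and Fubini's theorem give (iii).
\end{proof}

\subsection{The Transversal Brunn-Minkowski Inequality}

\begin{proposition}\label{local}
Let $s\le t_0<t<t_1<1$ be good times, put $\alpha_0=1-\alpha$ and $\alpha_1=\alpha$, and assume that the numbers
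$$\sigma_i=\min_{\ell\in I}\sigma^{(\alpha_i)}_{K,N}\big((t_1-t_0)\ell\big),\qquad i=0,1,$$
are finite. Then resampling in $\cC_I$ is possible on $(t_0,t,t_1)$ for the measures $\n_{t_0},\n_t,\n_{t_1}$, with exponent $p$ and $c_i=\alpha_i(\sigma_i/\alpha_i)^{N/p}$.
\end{proposition}

\begin{proof}
Let $\gamma\in\cC_I$ be random, of total mass one, with $\gamma_{t_i}\in B_i$ and $v_i\,\law(\gamma_{t_i})\le\n_{t_i}$. Here $v_0,v_1\ge0$ are constants, not both zero. Fix $\beta_0,\beta_1>0$ and $\varepsilon\in(0,1)$, put $\beta=\alpha_0\beta_0+\alpha_1\beta_1$, and let $O$ be an open neighborhood of $Z(B_0,B_1)$. We shall prove
\begin{equation}\label{window}
\beta\,\n_t(O)\ge(1-\varepsilon)\big(\sigma_0(\beta_0v_0)^{1/N}+\sigma_1(\beta_1v_1)^{1/N}\big)^N .
\end{equation}
By the equality case of H\"older's inequality, the supremum over $\beta_0,\beta_1$ of the last $N$-th power divided by $\beta$ is $(c_0v_0^{1/p}+c_1v_1^{1/p})^p$. So (\ref{window}) implies (\ref{V}).

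\medskip

{\em Step 1: Moving forward.} For $i=0,1$ and every good $T>t_i$ close enough to $t_i$, there is a random $\gamma^{i,T}\in\cC_I$ whose laws at the times $t_0$ and $t_1$ are those of $\gamma$, and such that
\begin{equation}\label{forward}
(1-\varepsilon)v_i\,\law(\gamma^{i,T}_T)\le\n_T .
\end{equation}
For $v_i=0$ there is nothing to prove. Otherwise, convert the label $v_i$ by (\ref{convert}). Apply Lemma \ref{rough} on $(t_0,T,t_1)$ if $i=0$, and on $(t_1,T,1)$ if $i=1$, with label zero at the later time. The coefficient $c_0$ of that lemma tends to $1$ as $T\to t_i$. Now use (\ref{star2}) and convert back.

\medskip

{\em Step 2: Spreading over time.} Let $\eta>0$ be small, $X=\gamma_{t_1}$ and $\ell=\ell(t_1,X)$. Let $\hat\ell$ be the smallest number of the form $\theta(1+\eta^2)^j$, $j\ge0$, with $\hat\ell\ge\ell$. Let $U$ be uniform on $[0,\eta]$ and independent of $X$, and put
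$$r_i=\hat\ell\,(t_i-s+\beta_iU),\qquad T_i=s+r_i/\ell\in[t_i,\ t_i+\beta_i\eta+\eta^2].$$
Given $(X,U)$, draw $X_i$ from the conditional law of $\gamma^{i,T}_T$ given $\gamma^{i,T}_{t_1}=X$, taken at $T=T_i$. By (C2), the points $(T_0,X_0)$, $(t_1,X)$, $(T_1,X_1)$ lie on one curve of $\cC_I$. Let $a$ be their common value of $\Phi$. Note that $X_i$ is within distance $O(\eta)$ of $B_i$.

Given $X$, the time $T_i$ has density at most $1/(\beta_i\eta)$. Thus (\ref{forward}) and Lemma \ref{level}(iii) give
$$(1-\varepsilon)\eta\beta_iv_i\,\law(a,X_i)\le da\otimes\m .$$
In particular, $(a,\hat\ell)$ has a density $g$ with respect to Lebesgue measure times counting measure. For almost every value of $(a,\hat\ell)$, the conditional law $\mu_i$ of $X_i$ satisfies
\begin{equation}\label{fiber}
(1-\varepsilon)\eta\beta_iv_i\,g(a,\hat\ell)\,\mu_i\le\m .
\end{equation}

\medskip

{\em Step 3: Transport for fixed $(a,\hat\ell)$.} Write $u=u_a$. We have $u(X_i)=r_i$ and $\sd(X_0,X_1)=r_1-r_0$, and $r_1$ is an increasing affine function of $r_0$. For every coupling $(X_0',X_1')$ of $\mu_0,\mu_1$,
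$$\E\,\sd^2(X_0',X_1')\ge\E\big(u(X_1')-u(X_0')\big)^2\ge\E(r_1-r_0)^2 ,$$
where the expectations are conditional on $(a,\hat\ell)$. Hence $(X_0,X_1)$ is optimal, and $\dW(\mu_0,\mu_1)=(t_1-t_0)\hat\ell+O(\eta)$. On the line the monotone coupling is the only optimal one. So every optimal coupling satisfies
$$u(X_i')=\hat\ell\,(t_i-s+\beta_iU'),\qquad\sd(X_0',X_1')=u(X_1')-u(X_0')$$
with a common $U'\in[0,\eta]$.

Let $z$ be an $\alpha$-midpoint of such a pair. Since $X_0'$ has the law of $X_0$, it lies on a curve $\gamma'\in\cC_I$ with $\varphi_s(\gamma'_s)=a$ and $\sd(\gamma'_s,X_0')=u(X_0')$, whose length $\ell'$ rounds up to $\hat\ell$. The broken geodesic from $\gamma'_s$ through $X_0'$ and $z$ to $X_1'$ has length $u(X_1')$, so it is minimizing. By Lemma \ref{level}(ii) it is part of a curve $\gamma''\in\cC_I$ of length $\ell'$. This curve passes through $z$ at the time
$$s+(\hat\ell/\ell')(t-s+\beta U')\in J:=[t,\ t+\beta\eta+\eta^2].$$
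Moreover, $\gamma''_{t_i}$ is within distance $O(\eta)$ of $B_i$. Since $\cC_I$ is compact, $z\in O$ once $\eta$ is small, uniformly in all choices.

Thus every $\alpha$-midpoint of $\mu_0,\mu_1$ is carried by the Borel set $E(a,\hat\ell)$ of all $x\in O$ for which some $T\in J$ satisfies $(T,x)\in C$, $\Phi(T,x)=a$, and $\ell(T,x)$ rounds up to $\hat\ell$. By (\ref{BM}) and (\ref{fiber}),
$$\m(E(a,\hat\ell))\ge(1-\varepsilon)\,\eta\,g(a,\hat\ell)\Big(\sum_{i=0,1}(\sigma_i-o(1))(\beta_iv_i)^{1/N}\Big)^N ,$$
where $o(1)\to0$ uniformly as $\eta\to0$.

\medskip

{\em Step 4: Summation.} By Lemma \ref{level}(iii), the sets $E(a,\hat\ell)$ for different $\hat\ell$ are disjoint, and
$$\int\sum_{\hat\ell}\m(E(a,\hat\ell))\,da\le\int_J\n_T(O)\,dT .$$
The density $g$ has total mass one. Divide by $\eta$ and let $\eta\to0$. Since $t$ is good, the right side converges to $\beta\,\n_t(O)$. This proves (\ref{window}).
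\end{proof}

\begin{proposition}\label{global}
Let $k<\pi^2$ and $k<\min_{\ell\in I}K\ell^2/p$. For all good times $s\le t_0<t<t_1<1$, resampling in $\cC_I$ is possible on $(t_0,t,t_1)$ for the measures $\n_{t_0},\n_t,\n_{t_1}$, with exponent $p$ and
$$c_0=\sigma^{(1-\alpha)}[k(t_1-t_0)^2],\qquad c_1=\sigma^{(\alpha)}[k(t_1-t_0)^2].$$
\end{proposition}

\begin{proof}
By Lemma \ref{coeff}(ii), there is $h>0$ such that these coefficients are at most those of Proposition \ref{local} whenever $t_1-t_0\le h$. So the claim holds in that case.

In general, choose good times $t_0=b_0<\dots<b_J=t_1$ that include $t$ and have gaps smaller than $h/2$. Let $\gamma,B_i,v_i$ be as at the start of the previous proof. Consider all random curves in $\cC_I$ that have the same laws as $\gamma$ at $t_0$ and $t_1$. For each of them, let $y_j\ge0$ be the largest number with $y_j^p\,\law(\gamma_{b_j})\le\n_{b_j}$. These numbers are bounded and upper semicontinuous in the law of the curve. Hence some curve maximizes $\sum_jy_j$.

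Resampling on $(b_{j-1},b_j,b_{j+1})$ leaves the laws at all other $b_i$ unchanged. By maximality, $y_j$ is therefore at least the value at $b_j$ of the solution of $y''+ky=0$ through $(b_{j\pm1},y_{j\pm1})$. Interpolate the $y_j$ by solutions of this equation between consecutive nodes. The interpolant satisfies $y''+ky\le0$ in the sense of distributions, and $y(t_i)\ge v_i^{1/p}$. As $k(t_1-t_0)^2<\pi^2$, the maximum principle gives
$$y(t)\ge c_0v_0^{1/p}+c_1v_1^{1/p}.$$
Finally, $\law(\gamma_t)$ is carried by $Z(B_0,B_1)$, so $\n_t(Z(B_0,B_1))\ge y(t)^p$. This is (\ref{V}).
\end{proof}

\section{From $\CD^*(K,N)$ to $\CD(K,N)$}\label{secfull}

\begin{theorem}\label{main}
Assume $\BM(K,N)$ with $N\in[2,\infty)$, and let $\nu_0,\nu_1\in\cP(\M,\sd,\m)$. Then there is a random geodesic $\gamma$, whose endpoints form an optimal coupling of $\nu_0,\nu_1$, with the following properties. Each $\gamma_t$ has a law $\nu_t=\rho_t\m$. For all $t,\lambda\in(0,1)$ and all continuous, concave, non-decreasing $\Psi:[0,\infty)\to\R$,
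\begin{equation}\label{Psi}
\begin{split}
\E\,\Psi\big(\rho_t(\gamma_t)^{-1/N}\big)\ge{}&(1-\lambda)\,\E\,\Psi\Big(\frac{\tau^{(1-t)}_{K,N}(\ell)}{1-\lambda}\,\rho_0(\gamma_0)^{-1/N}\Big)\\
&+\lambda\,\E\,\Psi\Big(\frac{\tau^{(t)}_{K,N}(\ell)}{\lambda}\,\rho_1(\gamma_1)^{-1/N}\Big),
\end{split}
\end{equation}
where $\ell$ is the length of $\gamma$ and $\Psi(\infty)=\sup\Psi$.
\end{theorem}

\begin{proof}
Put $V_i=1/\rho_i$ and fix an optimal coupling $\mathsf q$. By Lemma \ref{lengths}, the right side of (\ref{Psi}) is the same for all random $\gamma\in\cC$ with end laws $\nu_0,\nu_1$.

\medskip

{\em Step 1: One interval of lengths.} In this step we assume $N>2$ and put $p=N-1$. Let $I$ be an interval with compact closure in $(0,\infty)$, and restrict $\mathsf q$ to the pairs whose distance lies in $I$. We use Section \ref{sectrans} for the closure of $I$. Choose $k$ as in Proposition \ref{global}, and good times $s=s_0<s_1<\dots<s_J=s'$.

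Join the pairs by geodesics. Apply Lemma \ref{rough} on $(0,s,1)$ with the labels $V_0(\gamma_0)$ and $0$. Then apply it on $(s,s',1)$ with the labels $0$ and $V_1(\gamma_1)$. By Lemma \ref{lengths}, all lengths remain in $I$. We obtain
$$\big(\gamma_s,c^NV_0(\gamma_0)\big)\pk\m,\qquad\big(\gamma_{s'},c^NV_1(\gamma_1)\big)\pk\m ,$$
with a constant $c\le1$ that tends to $1$ as $s\to0$ and $s'\to1$, uniformly in $I$ and in $N\ge2$. By (\ref{convert}), the labels
$$v_0=c^N\ell^2V_0(\gamma_0),\qquad v_J=c^N\ell^2V_1(\gamma_1)/L(s',\gamma_{s'})$$
give packings of $\n_s$ and $\n_{s'}$.

Now proceed backwards. For $j=J-1,\dots,1$, resample on $(s,s_j,s_{j+1})$ by Proposition \ref{global}, using the labels $v_0$ and $v_{j+1}$. This produces the label $v_j=\Theta(v_0,v_{j+1})$ with $(\gamma_{s_j},v_j)\pk\n_{s_j}$. Record the current value $V^{(j)}$ of $V_0(\gamma_0)$. From then on keep $v_j$ and $V^{(j)}$ attached to $\gamma|_{[s_j,1]}$.

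Later resamplings do not change this part of the curve, its attached variables, or its speed $\ell$. They only couple it to a different initial part. Each $V^{(j)}$ has the law of $V_0(\gamma_0)$.

Fix $0<j<J$, and put $\alpha=(s_j-s)/(s'-s)$ and $\kappa=k(s'-s)^2$. The recursion for $v_j^{1/p}$ is linear with positive deterministic coefficients. If all $V^{(i)}$ were equal, it would be solved by a solution of $y''+ky=0$. Consequently,
$$v_j^{1/p}=(c^N\ell^2)^{1/p}\Big(\sigma^{(1-\alpha)}[\kappa]\,\bar V^{1/p}+\sigma^{(\alpha)}[\kappa]\,\big(V_1(\gamma_1)/L'\big)^{1/p}\Big),$$
where $L'=L(s',\gamma_{s'})$ and $\bar V^{1/p}=\sum_{i=j}^{J-1}\omega_i(V^{(i)})^{1/p}$, with deterministic weights $\omega_i\ge0$ of sum one.

By (\ref{convert}), the label $w_j=v_jL(s_j,\gamma_{s_j})/\ell^2$ satisfies $(\gamma_{s_j},w_j)\pk\m$. By (\ref{star1}), $L(s_j,\gamma_{s_j})\ge1-\alpha+\alpha L'$. H\"older's inequality therefore eliminates $L'$:
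$$w_j^{1/N}\ge\tau_0\bar V^{1/N}+\tau_1V_1(\gamma_1)^{1/N},$$
where
$$\tau_0=c\,(1-\alpha)^{1/N}\sigma^{(1-\alpha)}[\kappa]^{p/N},\qquad\tau_1=c\,\alpha^{1/N}\sigma^{(\alpha)}[\kappa]^{p/N}.$$
Since $p<N$, we have $\bar V^{1/N}\ge\sum_i\omega_i(V^{(i)})^{1/N}$. Concavity and monotonicity of $\Psi$ now give
\begin{equation}\label{piece}
\E\,\Psi(w_j^{1/N})\ge(1-\lambda)\,\E\,\Psi\Big(\frac{\tau_0V_0(\gamma_0)^{1/N}}{1-\lambda}\Big)+\lambda\,\E\,\Psi\Big(\frac{\tau_1V_1(\gamma_1)^{1/N}}\lambda\Big).
\end{equation}
Note that one random curve serves for all $j$, $\lambda$ and $\Psi$.

\medskip

{\em Step 2: All lengths.} Let $N\ge2$ and $N_n=N+1/n$. By Lemma \ref{toBM}(ii), Step 1 applies with $N_n$ in place of $N$. Partition $(1/n,D]$ into finitely many intervals $I$ of length at most $1/n$, and use
$$k=\min\Big\{\pi^2,\ \inf_{\ell\in I}\frac{K\ell^2}{N_n-1}\Big\}-\frac1n .$$
Choose times $s_j$ that are good for all these intervals and divide $[0,1]$ into parts shorter than $1/n$.

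On the part of $\mathsf q$ with length zero, use constant curves. There $V_0=V_1$ by Lemma \ref{lengths}. With this label, (\ref{piece}) holds for $\tau_0=1-\alpha$ and $\tau_1=\alpha$. On the part with length in $(0,1/n]$, use any geodesics and the label zero. Then (\ref{piece}) holds for $\tau_0=\tau_1=0$.

By (C2), parts with different lengths occupy disjoint sets at each time $s_j$. Their sum is thus a random curve $\gamma^n\in\cC$ with end laws $\nu_0,\nu_1$ and packings $(\gamma^n_{s_j},w^n_j)\pk\m$. It satisfies (\ref{piece}) with $N_n$ in place of $N$, and with $\tau_0,\tau_1$ now functions of the length.

\medskip

{\em Step 3: The limit.} Along a subsequence, $\gamma^n$ converges in law to some $\gamma\in\cC$. Fix $t\in(0,1)$ and choose $j=j(n)$ with $s_j\to t$. The expectations $\E w^n_j$ are bounded by the measure of a fixed ball. Along a further subsequence, $(\gamma^n_{s_j},w^n_j)$ therefore converges in law to a packing $(\gamma_t,w)\pk\m$.

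Since $|\Psi(w^{1/N_n})|\le\mathrm{const}\cdot(1+w^{1/2})$, the left sides of (\ref{piece}) converge to $\E\,\Psi(w^{1/N})$ by uniform integrability. For each fixed length $\ell$, the coefficients $\tau_0,\tau_1$ converge to $\tau^{(1-t)}_{K,N}(\ell)$ and $\tau^{(t)}_{K,N}(\ell)$ in $(0,\infty]$. By Lemma \ref{lengths}, the right sides of (\ref{piece}) are integrals against the fixed measures $\nu_0,\nu_1$. Fatou's lemma shows that $\E\,\Psi(w^{1/N})$ is at least the right side of (\ref{Psi}).

Taking $\Psi(r)=\min\{br,1\}$ with $b\to\infty$ shows that $w>0$ almost surely. Hence $\law(\gamma_t)=\rho_t\m$ for some $\rho_t$, and $\E[w|\gamma_t]\le1/\rho_t(\gamma_t)$. The function $w\mapsto\Psi(w^{1/N})$ is concave and non-decreasing, so Jensen's inequality yields (\ref{Psi}).
\end{proof}

\begin{theorem}[$\CD^e(K,N)\Leftrightarrow\CD^*(K,N)\Leftrightarrow\CD(K,N)$]\label{equiv}
Let $K\in\R$ and $N\in(1,\infty)$. On every metric measure space, the conditions $\CD(K,N)$, $\CD^*(K,N)$ and $\CD^e(K,N)$ are equivalent. For $N\ge2$ they are also equivalent to $\BM(K,N)$.
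\end{theorem}

\begin{proof}
{\em The case $N\ge2$.} By Lemma \ref{coeff}(iii), $\CD(K,N)$ implies $\CD^*(K,N)$. In view of Lemma \ref{toBM}, it remains to derive $\CD(K,N)$ and $\CD^e(K,N)$ from (\ref{Psi}).

For $N'\ge N$ take $\Psi(r)=r^{N/N'}$ and $\lambda=t$. Lemma \ref{coeff}(iii) gives $t\,(\tau^{(t)}_{K,N}/t)^{N/N'}\ge\tau^{(t)}_{K,N'}$, and (\ref{CD}) follows.

Next let $\nu_0,\nu_1$ have finite entropy. Take $\Psi(r)=\log(r+\delta)$ and let $\delta\searrow0$. Using $\tau\ge\sigma$, Lemma \ref{coeff}(i) and Jensen's inequality, we obtain
\begin{equation}\label{linear}
\sH(\nu_t)\ge(1-\lambda)\sH(\nu_0)+\lambda\sH(\nu_1)+G_N\big(K\dW(\nu_0,\nu_1)^2\big),
\end{equation}
where
$$G_N(\kappa)=N(1-\lambda)\log\frac{\sigma^{(1-t)}[\kappa/N]}{1-\lambda}+N\lambda\log\frac{\sigma^{(t)}[\kappa/N]}{\lambda}.$$
For $a,b>0$ we have $\log(a+b)=\max_\lambda\big[(1-\lambda)\log\frac a{1-\lambda}+\lambda\log\frac b\lambda\big]$. So (\ref{CDe}) is exactly (\ref{linear}) for the best $\lambda$.

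\medskip

{\em The case $1<N<2$.} Assume any of the three conditions. By Lemma \ref{toBM} and the first case, the space satisfies $\BM(K,N)$ and $\CD(K,2)$. We claim that it is essentially non-branching.

Apply (\ref{BM}) to the uniform distribution on $B_1(x)$ and to $\delta_x$. This gives $\m(\overline{B_r(x)})\ge\mathrm{const}\cdot r^N\m(B_1(x))$ for $r<1$. Hence the Hausdorff dimension of $\M$ is at most $N<2$.

By $\CD(K,2)$, the space is locally doubling \cite{sb} and has a local Poincar\'e inequality \cite{ra}. By Cheeger's theorem \cite{che}, it is covered up to a null set by charts $(U,f:U\to\R^d)$ with $f$ Lipschitz and $\m(U)>0$. In such a chart, the minimal weak upper gradient of a Lipschitz function is almost everywhere a norm of its differential in $\R^d$. By \cite[Theorem 1.1]{dmr}, $f_*(\m|_U)$ is absolutely continuous with respect to Lebesgue measure. Since Lipschitz maps do not increase Hausdorff dimension, $d\le1$.

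Every norm in dimension at most one is Euclidean, so the Cheeger energy is quadratic. As $\CD(K,2)$ implies $\CD(K,\infty)$ \cite{sb}, the space is an $\mathsf{RCD}(K,\infty)$ space \cite{agsb,agmr}. Such spaces are essentially non-branching \cite{rs}, which proves the claim. On essentially non-branching spaces, $\CD^e(K,N)\Leftrightarrow\CD^*(K,N)$ by \cite[Theorem 3.12]{eks}, and $\CD^*(K,N)\Leftrightarrow\CD(K,N)$ by \cite{cm,li}.
\end{proof}

\begin{remark}\label{one}
A $\CD^*(K,1)$ space satisfies $\CD^*(K,3/2)$, so it is essentially non-branching by the proof above. It therefore satisfies $\CD^e(K,1)$ by \cite[Theorem 3.12]{eks}.
\end{remark}

\section{Tensorization}\label{sectensor}

The product $\M_1\otimes\M_2$ carries the metric $(\sd_1^2+\sd_2^2)^{1/2}$ and the measure $\m_1\otimes\m_2$. In this section all random variables are bounded and defined on probability spaces. We write $\sH(X,Y,\dots)$ for the entropy $\sH$ of a joint law with respect to the product of the reference measures.

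\begin{lemma}[Exchange of coordinates]\label{exchange}
Assume that bounded sets in $\M_1,\M_2$ have finite measure. Let $\mu,\mu'\in\cP(\M_1\otimes\M_2)$ have finite entropy, and let $b_1,b_2>0$. Then there is a coupling $((X,Y),(X',Y'))$ of $\mu,\mu'$ which is optimal for the cost $c=b_1\sd_1^2+b_2\sd_2^2$ and satisfies
\begin{equation}\label{fischer}
\sH(X,Y')+\sH(X',Y)\ge\sH(\mu)+\sH(\mu').
\end{equation}
\end{lemma}

\begin{proof}
For $\varepsilon>0$, let $\mathsf q_\varepsilon$ minimize $\int c\,d\mathsf q+\varepsilon\,\mathsf{Ent}(\mathsf q|\mu\otimes\mu')$ among the couplings of $\mu,\mu'$. The cost is bounded and continuous on the supports. So $\mathsf q_\varepsilon$ exists, its density with respect to $\mu\otimes\mu'$ is $e^{-c/\varepsilon}$ times a function of each of the two points, and its weak cluster points as $\varepsilon\to0$ are optimal; see e.g.\ \cite{bgn}. With respect to the reference measures, its density has the form
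$$F(x,y)\,F'(x',y')\,e^{-b_1\sd_1^2(x,x')/\varepsilon}\,e^{-b_2\sd_2^2(y,y')/\varepsilon}.$$
Hence $X$ and $Y'$ are independent given $(X',Y)$, and $X'$ and $Y$ are independent given $(X,Y')$.

The entropy $h=\sH(X,Y,X',Y')$ is finite. So are the entropies of all subvectors, because the supports have finite measure. The two independence relations read
\begin{align*}
\sH(X',Y)&=\sH(X,Y,X')+\sH(Y,X',Y')-h,\\
\sH(X,Y')&=\sH(X,Y,Y')+\sH(X,X',Y')-h.
\end{align*}
Submodularity of entropy gives
\begin{align*}
\sH(X,Y,X')+\sH(X,Y,Y')-h&\ge\sH(X,Y),\\
\sH(Y,X',Y')+\sH(X,X',Y')-h&\ge\sH(X',Y').
\end{align*}
Adding proves (\ref{fischer}) for $\mathsf q_\varepsilon$. It passes to a cluster point by upper semicontinuity.
\end{proof}

For linear transport maps in Euclidean space, (\ref{fischer}) is Fischer's inequality $\det A\le\det A_{11}\det A_{22}$ for positive definite block matrices. Entropy inequalities of a similar form, for coordinatewise minima and maxima, appear in the transport proofs of the four functions theorem \cite{grst,mmr}.

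\begin{theorem}[Tensorization]\label{tensor}
Let $K\in\R$ and $k\ge2$. For $i=1,\dots,k$, let $(\M_i,\sd_i,\m_i)$ be a metric measure space satisfying $\CD^*(K,N_i)$ with $N_i\in[1,\infty]$. Then $\bigotimes_{i=1}^k(\M_i,\sd_i,\m_i)$ satisfies $\CD(K,\sum_{i=1}^kN_i)$. In particular, this holds if each factor satisfies $\CD(K,N_i)$.
\end{theorem}

\begin{proof}
Since $\CD$ implies $\CD^*$, induction reduces the claim to $k=2$. Put $N=N_1+N_2$ and fix $t,\lambda\in(0,1)$.

If $N<\infty$, Theorem \ref{equiv} and Remark \ref{one} show that each factor satisfies $\CD^e(K,N_i)$, and hence (\ref{linear}) with $G_{N_i}$. If $N=\infty$, both factors satisfy $\CD(K,\infty)$. We then replace $N_1,N_2$ by $\infty$, take $\lambda=t$, and put $G_\infty(\kappa)=t(1-t)\kappa/2$. In both cases the functions $G_{N_i}$ are convex, and
\begin{equation}\label{sub}
G_{N_1}(\kappa_1)+G_{N_2}(\kappa_2)\ge G_N(\kappa_1+\kappa_2).
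\end{equation}

Let $\nu_0,\nu_1\in\cP(\M_1\otimes\M_2)$ have finite entropy, and put $W=\dW(\nu_0,\nu_1)$. Define
$$h^*=\sup\big\{\sH(X_0,Y_1):((X_0,Y_0),(X_1,Y_1))\text{ is an optimal coupling of }\nu_0,\nu_1\big\}.$$
All entropies that occur are bounded above, so Lemma \ref{exchange} shows that $h^*$ is finite. Choose an optimal coupling for which $h:=\sH(X_0,Y_1)\ge h^*-\varepsilon$. Put $W_1^2=\E\,\sd_1^2(X_0,X_1)$ and $W_2^2=\E\,\sd_2^2(Y_0,Y_1)$, so that $W_1^2+W_2^2=W^2$.

\medskip

{\em Step 1: Moving one coordinate at a time.} Cyclical monotonicity shows that, given $X_0$, the coupling $(Y_0,Y_1)$ is optimal in $\M_2$. Apply (\ref{linear}) to the conditional laws, integrate, and add $\sH(X_0)$. We obtain a random vector $(X_0,Y_0,Y_t,Y_1)$ in which $(X_0,Y_0)$ and $(X_0,Y_1)$ have their previous laws, and
\begin{gather*}
\E\Big[\frac{\sd_2^2(Y_0,Y_t)}t+\frac{\sd_2^2(Y_t,Y_1)}{1-t}\Big]=W_2^2,\\
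\sH(X_0,Y_t)\ge(1-\lambda)\sH(\nu_0)+\lambda h+G_{N_2}(KW_2^2).
\end{gather*}
Likewise, given $Y_1$, the original coupling $(X_0,X_1)$ is optimal in $\M_1$. This yields a random vector $(X_0,X_t,X_1,Y_1)$ in which $(X_0,Y_1)$ and $(X_1,Y_1)$ have their previous laws, and
\begin{gather*}
\E\Big[\frac{\sd_1^2(X_0,X_t)}t+\frac{\sd_1^2(X_t,X_1)}{1-t}\Big]=W_1^2,\\
\sH(X_t,Y_1)\ge(1-\lambda)h+\lambda\sH(\nu_1)+G_{N_1}(KW_1^2).
\end{gather*}
Glue the two vectors along $(X_0,Y_1)$.

\medskip

{\em Step 2: Exchange.} Replace the coupling between $(X_0,Y_t)$ and $(X_t,Y_1)$ by the one from Lemma \ref{exchange}, with $b_1=1/t$ and $b_2=1/(1-t)$. Keep $Y_0$ attached to the first pair and $X_1$ to the second. Mark the new variables by a tilde.

The terms $\E\,\sd_2^2(Y_0,Y_t)$ and $\E\,\sd_1^2(X_t,X_1)$ are unchanged, and the weighted sum of the other two does not increase. Thus $\tilde Z_r=(\tilde X_r,\tilde Y_r)$, $r=0,t,1$, satisfies
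$$W^2\le\E\,\sd^2(\tilde Z_0,\tilde Z_1)\le\E\Big[\frac{\sd^2(\tilde Z_0,\tilde Z_t)}t+\frac{\sd^2(\tilde Z_t,\tilde Z_1)}{1-t}\Big]\le W^2 .$$
So $(\tilde Z_0,\tilde Z_1)$ is an optimal coupling of $\nu_0,\nu_1$, and the law of $\tilde Z_t$ is a $t$-midpoint. In particular $\sH(\tilde X_0,\tilde Y_1)\le h^*\le h+\varepsilon$. By (\ref{fischer}) and (\ref{sub}),
\begin{align*}
\sH(\tilde Z_t)&\ge\sH(X_0,Y_t)+\sH(X_t,Y_1)-\sH(\tilde X_0,\tilde Y_1)\\
&\ge(1-\lambda)\sH(\nu_0)+\lambda\sH(\nu_1)+G_N(KW^2)-\varepsilon .
\end{align*}
These midpoints are carried by a fixed set of finite measure, and their entropies are bounded below. They are therefore tight. A cluster point as $\varepsilon\to0$ is a $t$-midpoint satisfying (\ref{linear}).

\medskip

{\em Step 3: Conclusion.} If $N<\infty$, the best choice of $\lambda$ gives (\ref{CDe}) for each $t$ with some $t$-midpoint. The product is proper and geodesic, so it satisfies $\BM(K,N)$ by Lemma \ref{toBM}(i). Since $N\ge2$, Theorem \ref{equiv} gives $\CD(K,N)$.

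If $N=\infty$, iterate the case $t=1/2$ over the dyadic times. The continuous extension is a geodesic, and by upper semicontinuity $\sH$ satisfies the required inequality along it, as in \cite{sa}.
\end{proof}

\section{Geometric Consequences}

In \cite[Section 6]{bs}, the geometric estimates for general $\CD^*(K,N)$ spaces are obtained with non-sharp constants. Theorem \ref{equiv} makes the results of \cite[Section 2]{sb} available, and these are sharp.

\begin{corollary}
Let $(\M,\sd,\m)$ satisfy $\CD^*(K,N)$ or $\CD^e(K,N)$ with $N\in(1,\infty)$.
\begin{itemize}
\item[(i)] (Brunn-Minkowski) Let $A_0,A_1$ be compact sets of positive measure, and let $A_t$ be the set of $t$-midpoints of pairs in $A_0\times A_1$. Then
$$\m(A_t)^{1/N}\ge\tau^{(1-t)}_{K,N}(\theta)\,\m(A_0)^{1/N}+\tau^{(t)}_{K,N}(\theta)\,\m(A_1)^{1/N},$$
where $\theta$ is the minimal distance in $A_0\times A_1$ if $K\ge0$, and the maximal one if $K<0$.
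\item[(ii)] (Bonnet-Myers) If $K>0$, the diameter is at most $\pi\sqrt{(N-1)/K}$.
\item[(iii)] (Bishop-Gromov) If $K>0$, then for $x\in\M$ and $0<r<R\le\pi\sqrt{(N-1)/K}$,
$$\frac{\m(\overline{B_r(x)})}{\m(\overline{B_R(x)})}\ge\frac{\int_0^r\sin\big(t\sqrt{K/(N-1)}\big)^{N-1}dt}{\int_0^R\sin\big(t\sqrt{K/(N-1)}\big)^{N-1}dt}.$$
For $K<0$ the same holds for all $0<r<R$, with $\sinh$ and $|K|$ in place of $\sin$ and $K$.
\end{itemize}
\end{corollary}

\begin{remark}
The global hypothesis in Theorem \ref{equiv} cannot be weakened to a local one. Rajala \cite{rc} constructed a complete geodesic space that satisfies $\CD(0,4)$ locally, but $\CD(K,N)$ globally for no $K$ and $N$. Of the two main theorems of \cite{bs}, the local-to-global theorem thus needs some restriction on branching, while the tensorization theorem needs none.
\end{remark}

\end{document}
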